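\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\M}{\mathfrak{m}}
\newcommand{\Loops}{\mathcal{C}}
\newcommand{\Count}{\mathcal{N}}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\vc}{{\sf c}}
\newcommand{\vq}{{\sf q}}
\newcommand{\vr}{{\sf r}}
\newcommand{\vv}{{\sf v}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Pan-rational groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is pan-rational if its growth series is rational for every finite generating set. Duchin and Shapiro proved that the integer Heisenberg group $H$ is pan-rational, and asked which nilpotent groups are. We show that they are exactly the ones that are virtually $\Z^d$ or virtually $H\times\Z^d$. More generally, we classify the pan-rational groups of polynomial growth. The property turns out not to be a commensurability invariant, and it can fail in an extension of $H$ of index two. Rationality comes from Minkowski's inequality for mixed areas. Irrationality comes mainly from pairs of generating sets whose balls differ by a set that can be described exactly.
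\end{abstract}

\maketitle

\section{Introduction}

The growth series of a finitely generated group records the number of elements in each ball of a word metric. The rate of growth is the same for all generating sets, but the nature of the series is not: it can be a rational function for one generating set and transcendental for another. A group is called \emph{pan-rational} if the series is rational for all finite symmetric generating sets.

Duchin and Shapiro \cite{ds} proved that the integer Heisenberg group $H$ is pan-rational. They asked which nilpotent groups have this property, and they expected their theorem to extend to all groups that are virtually $H\times\Z^d$. We answer their question.

\begin{theorem}\label{thm:nilpotent}
A finitely generated nilpotent group is pan-rational if and only if it is virtually $\Z^d$ or virtually $H\times\Z^d$ for some $d\ge0$.
\end{theorem}

For finite extensions the expectation is false, and one more invariant is needed. By Gromov's theorem \cite{gromov}, a group $G$ of polynomial growth has a torsion-free nilpotent normal subgroup $N$ of finite index. Conjugation gives a representation $\rho$ of $G$ on $V=N^{\rm ab}\otimes\Q$. It has finite image, and up to isomorphism it is independent of $N$.

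\begin{theorem}\label{thm:main}
A finitely generated group $G$ of polynomial growth is pan-rational if and only if one of the following holds.
\begin{enumerate}
\item $G$ is virtually abelian.
\item $G$ is virtually $H\times\Z^d$ for some $d\ge0$, and $\rho$ is trivial.
\item $G$ is virtually $H$ or $H\times\Z$, and $\rho(G)=\{\pm1\}$.
\end{enumerate}
\end{theorem}

If $G$ is nilpotent then $\rho$ is unipotent with finite image, hence trivial. So Theorem~\ref{thm:nilpotent} is a special case. Some examples are collected in the last section.

\subsection{Literature}

Hyperbolic groups are pan-rational by Cannon's method \cite{cannon}, and case (1) above is a theorem of Benson \cite{benson83}. Benson \cite{benson87} and Shapiro \cite{shapiro} treated the standard generators of $H$, and \cite{ds} treats all of its generating sets. In the other direction, Stoll \cite{stoll96} showed that a nilpotent group of class two with infinite cyclic commutator subgroup and Heisenberg rank at least two has both a rational and a transcendental growth series. To our knowledge these were the only groups of polynomial growth for which pan-rationality had been decided. The picture is now as follows, with the new entries in bold.

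\begin{center}
\begin{tabular}{l|l}
Pan-rational & Not pan-rational\\ \hline
virtually abelian groups & Stoll's groups\\
$H$ & {\bf all remaining groups}\\
{\bf all groups in cases (2) and (3)} & {\bf of polynomial growth}
\end{tabular}
\end{center}

Several earlier ideas are used below. Counting by patterns over polyhedra is Benson's. Chipping area off a path, and comparing two quadratic heights through their linear difference, come from \cite{ds}. Irrational leading coefficients were Stoll's obstruction in \cite{stoll96}, and the gathering of letters into boundedly many blocks is in the spirit of \cite{stoll98}. Our exchanges are the Graver bases of integer programming.

There are related negative results for other series. Evetts \cite{evetts} used growth strictly between two powers of $n$ to study conjugacy growth in Heisenberg groups; see also \cite{vandeputte}. Bodart \cite{bodart} showed that a Green series of the Bishop--Elder group $H\rtimes C_2$ \cite{be} is not D-finite. Adapting a method of Garrabrant and Pak \cite{gp}, he isolates the paths that use a special letter only a few times. Section~\ref{sec:isolation} has a similar aim, but it counts elements instead of paths and works by a different mechanism.

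\section{Outline}

Suppose $G$ is virtually $H\times\Z^d$ and $\rho(G)\subseteq\{\pm1\}$. We sort the words of each length into \emph{fibers}, inside which an element is determined by its central coordinate, or \emph{height}. Thin fibers are counted by finite automata. In a fat fiber the heights form a progression without gaps, so only the extreme heights matter (Section~\ref{sec:patterns}).

A highest word cannot be improved by a bounded change. This is a linear condition, and it forces the word to follow the boundary of a convex polygon. If the word goes round at most once, Minkowski's inequality shows that its area is globally optimal (Section~\ref{sec:highest}). This gives rationality in cases (2) and (3) (Section~\ref{sec:series}). The proof does not use the theorem of \cite{ds}.

For the converse we avoid computing any growth function in full. We build two generating sets that differ only by central factors, and whose balls differ only in the values of words of a prescribed form (Section~\ref{sec:isolation}). We can then work inside a small subgroup, and five explicit counts cover all but one family of groups (Section~\ref{sec:irrational}). In that family a highest word can go round its polygon slightly more than once, which adds a logarithmic factor to a term of the growth function (Section~\ref{sec:overlap}).

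\subsection{Example: the multiplication table}

Let $t$ act on $H$ by swapping the standard generators $x$ and $y$. In $H\rtimes\langle t\rangle$ we have $x^itx^jtx^ktx^l=x^iy^jx^ky^l\,t$. Once $i+k$ and $j+l$ are fixed, this element depends only on the product $jk$. Erd\H{o}s \cite{erdos} showed that the $n\times n$ multiplication table has $o(n^2)$ distinct entries. So these words take $o(n^3)$ values at length $n$, though more than $n^{3-\varepsilon}$. No rational series behaves in this way. The task of Section~\ref{sec:isolation} is to extract such a count from the growth function.

\section{Background}

\subsection{Growth}

Generating sets are finite and symmetric. We include the identity, so the ball of radius $n$ is $S^n$. Put $\beta_S(n)=|S^n|$. A polynomially bounded integer sequence has a rational generating function exactly when it is eventually a quasi-polynomial; we then call the sequence \emph{rational}. A rational sequence $f$ cannot satisfy either of the following for an integer $k$:
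\begin{itemize}
\item[(I1)] $f(n)\sim\alpha n^k$ with $\alpha\notin\Q$;
\item[(I2)] $f(n)=o(n^k)$ and $f(n)/n^{k-1}\to\infty$.
\end{itemize}

\subsection{Presburger sets}

A subset of $\Z^k$ is \emph{Presburger} if it is a finite Boolean combination of solution sets of linear inequalities and congruences with integer coefficients. We use three facts.
\begin{itemize}
\item[(P1)] Presburger sets are closed under projection. Each is a finite union of \emph{linear sets} $x_0+\N y_1+\dots+\N y_r$ with linearly independent \emph{periods} $y_i$ \cite{gs,es}.
\item[(P2)] Let $Y\subset\Z^k\times\N$ be Presburger with finite slices, and let $f$ be a polynomial over $\Q$. Then $n\mapsto\sum_{(x,n)\in Y}f(x)$ is eventually a quasi-polynomial \cite{benson83,benson87}.
\item[(P3)] The vectors that count the occurrences of each letter in the words of a regular language form a Presburger set \cite{parikh}.
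\end{itemize}

\subsection{Mal'cev coordinates}

Let $\g$ be the rational Lie algebra of $N$ \cite{segal}, so that $V=\g/[\g,\g]$. The set $\log N$ contains a lattice of $\g$. The group $G$ is virtually $H\times\Z^d$ exactly when $\g\cong\h\oplus\Q^d$, where $\h$ is the Heisenberg algebra.

Finite groups have no higher cohomology with coefficients in rational vector spaces. Hence the inclusion $N\subset\exp\g$ extends to an embedding of $G$ in $\exp\g\rtimes G/N$. Projecting to $V$ gives the \emph{position} map $\pi\colon G\to V$. It satisfies
$$\pi(gg')=\pi g+\rho(g)\pi g',$$
and on $N$ it is the abelianization map. Conjugating the embedding replaces $\pi g$ by $\pi g+\rho(g)v_0-v_0$, for any $v_0\in V$ we like. We call this \emph{moving the origin}.

\subsection{Area}

In a plane with area form $\wedge$, a polygonal path with edges $\vv_1,\vv_2,\dots$ has signed area $A=\frac12\sum_{i<j}\vv_i\wedge\vv_j$. Let $\Omega,\Omega'$ be convex polygons, and let $\vv_i$ be the counterclockwise edges of $\Omega'$. The sum below is twice their mixed area, and Minkowski's inequality \cite{schneider} says that
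\begin{equation}\label{eq:minkowski}
\sum_i\max_{\vq\in\Omega}\vq\wedge\vv_i\ \ge\ 2\sqrt{|\Omega|\,|\Omega'|}.
\end{equation}

\section{Patterns}\label{sec:patterns}

In Sections~\ref{sec:patterns}--\ref{sec:series} we assume that $\g=\h\oplus\Q^d$ and $\rho(G)\subseteq\{\pm1\}$, and we fix a generating set $S$.

\subsection{Heights, loops and fibers}

Identify $V$ with a $G/N$-invariant complement of $[\g,\g]=\Q$. The bracket descends to an area form $\wedge$ on a plane $\M$, a quotient of $V\otimes\R$. The \emph{shadow} $\bar g\in\M$ is the image of $\pi g$, and the \emph{height} $z(g)$ is the coordinate of $g$ in $[\g,\g]$. Then
$$z(gg')=z(g)+z(g')+\tfrac12\rho(g)\,\bar g\wedge\bar g',$$
and $g$ is determined by $(gN,\pi g,z(g))$. We scale so that all heights and all $\frac12\bar g\wedge\bar g'$ are integers.

The prefixes of a word $w$ are its \emph{slots}, and their shadows trace a path in $\M$. The height of $w$ is the area of this path plus the heights of the letters.

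A \emph{loop} is a nonempty word of length at most $[G:N]$ with value in $N$. Let $\Loops$ be the set of loops. Every word of length $[G:N]$ contains one. A loop $c$ is \emph{null} if $\bar c=0$, and $c,c'$ are \emph{parallel} if $\bar c\wedge\bar c'=0$. To \emph{insert a copy of $c$} at a slot $q$ is to insert the word $c^{\rho(q)}$ there. This adds $(\pi c,|c|)$ to $(\pi w,|w|)$, preserves $wN$, and adds
\begin{equation}\label{eq:insert}
\eta_c(q)-\tfrac12\bar w\wedge\bar c,\qquad\text{where }\ \eta_c(q)=\bar q\wedge\bar c+\rho(q)z(c),
\end{equation}
to the height. So moving a copy of $c$ changes the height by the change in $\eta_c$. When several copies of the same loop are moved, their effects add.

Let $\kappa\ge1$ be an integer bounding the change of every $\eta_c$ between consecutive slots, and put $D=\kappa!$. A \emph{fiber} $p$ is a nonempty set consisting of all words with given values of $wN$, $\pi w$, $|w|$ and $z(w)\bmod D$. Let $E(p)$ be its set of heights. Then $\beta_S(n)$ is the sum of $|E(p)|$ over the fibers of length $n$.

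\begin{lemma}[Chipping]\label{lem:chip}
Suppose that $w\in p$ contains $x$ consecutive copies of $c$, and that at some other slot $\eta_c$ is smaller by $\eta>0$. Then $z(w)-T\in E(p)$ for every multiple $T$ of $D$ with $0\le T\le(x-2\kappa)\eta$. The same holds with the signs reversed.
\end{lemma}

\begin{proof}
Let $Y$ be the set of amounts in $[0,\eta]$ by which moving one copy can lower the height. It contains $0$ and $\eta$, and consecutive elements differ by at most $\kappa$. Its least positive element $\theta$ therefore divides $D$. Write $T/\theta=s\eta+y+r$ with $s\in\N$, $y\in Y$ and $0\le r<\kappa$. Lower $s\theta$ copies by $\eta$ each, $\theta$ copies by $y$ each, and $r$ copies by $\theta$ each. This uses at most $T/\eta+2\kappa$ copies.
\end{proof}

A \emph{unit} of type $c$ consists of $D$ consecutive copies of $c$.

\begin{lemma}[Bounded skeletons]\label{lem:skeleton}
There is a $K_0$ such that every fiber contains a highest word, and a lowest word, obtained by inserting units into a word of length at most $K_0$.
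\end{lemma}

\begin{proof}
Cut a highest word into pieces, each a single letter (cost $2$) or a run of copies of one loop (cost $1$). Choose the word and the cutting to have least total cost. There are never $[G:N]$ single letters in a row, since they would contain a loop.

Suppose some loop $c$ has $D+1$ runs. Moving any of them to the run with largest $\eta_c$ raises the height by a nonnegative integer. Among these $D$ integers, some nonempty subfamily has sum divisible by $D$. Moving those runs keeps the fiber, does not lower the height, and reduces the cost, a contradiction. So the number of pieces is bounded. Now divide each run into units and fewer than $D$ remaining copies. Lowest words are treated in the same way.
\end{proof}

\subsection{Pattern words}

Enlarge $K_0$ to be at least $3[G:N]+D\sum_{c\in\Loops}|c|$.

\begin{definition}
A \emph{skeleton} is a word of length at most $K_0$. A \emph{pattern word} is a skeleton with units inserted at its slots. It is \emph{positive} if all its units are at slots with $\rho=1$. Its \emph{multiplicity} $x\in\N^{\Loops}$ counts the units of each type. A \emph{block} is a run of units of one type. A \emph{pattern} is a skeleton together with a placement of one block of each type. It defines a pattern word $w(x)$ for each $x\in\N^\Loops$.
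\end{definition}

There are finitely many patterns. By \eqref{eq:insert}, the fiber of a pattern word depends only on its skeleton and on
$$P(x)=D\sum_cx_c(\pi c,|c|).$$
Moving all units to the front shows that every fiber contains a positive pattern word.

We can gather the units of each type, one type after another, at the best slot that they occupy. This does not lower the height, so the highest word in Lemma~\ref{lem:skeleton} can be taken of the form $w(x)$. So can the lowest. In a positive word, all units whose shadows point in a given direction agree on which slot is best. We can then gather by direction as well.

For a pattern word $w$, let $\gamma(w)$ be the path formed by the shadows of its units. Let $m(w)$ be one plus the number of non-null units, and let $b(w)$ be the sum of $D\rho(q)z(c)$ over the null units. Then
\begin{equation}\label{eq:height}
z(w)=A(\gamma(w))+b(w)+O(m(w)).
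\end{equation}

By Gordan's lemma, the monoid of pairs $(y,y')\in\N^\Loops\times\N^\Loops$ with $P(y)=P(y')$ is finitely generated. Fix a finite generating set that includes the pairs $(e_c,e_c)$ of basis vectors, and call its members \emph{exchanges}. To perform an exchange is to delete the units $y$ and insert the units $y'$. This preserves the fiber.

Suppose two pattern words with multiplicities $x,x'$ have the same position and length. Apply Gordan's lemma with an extra coordinate for the difference of their skeletons. It gives
\begin{equation}\label{eq:decomp}
(x,x')=(\text{a sum of exchanges})+(\text{one nonnegative pair of bounded size}).
\end{equation}

\subsection{Thin and fat fibers}

A pattern word is \emph{$K$-fat} if it has at least $K$ units of each of two non-parallel types. A fiber is \emph{$K$-fat} if some $K$-fat pattern word has the same position and length. This is a Presburger condition.

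\begin{lemma}[Thin fibers]\label{lem:thin}
For each $K$, the sum of $|E(p)|$ over the fibers of length $n$ that are not $K$-fat is a rational sequence.
\end{lemma}

\begin{proof}
Take a word in such a fiber and cut it at two slots. Delete loops from the three pieces until each is shorter than $[G:N]$. Reinsert the deleted loops as units, putting the remainders modulo $D$ into the skeleton. The resulting pattern word is not $K$-fat. Hence all but boundedly many of the deleted loops have shadows on one line $\R\bar c$, and both slots have shadows boundedly close to that line.

Let one of the two slots be the one whose shadow is farthest from the origin. Either this shadow is close to only one of the finitely many lines, or the whole path is bounded. In both cases the path lies in one of finitely many strips.

In a strip, use coordinates $(a,b)$ with $b$ bounded. The words that stay in the strip are read by a finite automaton whose state at a slot $q$ consists of $qN$ and $b$. The area is $-\int b\,da$ plus the final value of $\frac12ab$. So, given the final state, the position, length and height are linear in the number of uses of each transition. By (P3) and (P1), the tuples $(wN,\pi w,z(w),|w|)$ that arise form a Presburger set. Restrict to fibers that are not $K$-fat and apply (P2).
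\end{proof}

\begin{lemma}[Extreme words are fat]\label{lem:fat}
For each $K_1$ there is a $K_2$ with the following property. If a pattern word $w$ in a $K_2$-fat fiber is not $K_1$-fat, then that fiber contains a higher pattern word, which is positive if $w$ is. It also contains a lower one.
\end{lemma}

\begin{proof}
Implied constants here are independent of $K_1$ and of a parameter $K\gg K_1$. Apply \eqref{eq:decomp} to $w$ and a $K_2$-fat word. If $K_2\gg K$, we can choose at most $2K$ of the summands which together insert at least $K$ units of each of two non-parallel types. Perform them on $w$, inserting at the front. Then move all non-null units to the front, one block for each type. Call the result $w'$ and put $m=m(w')$. We have $m\ge K$, $m(w)=O(m)$ and $b(w')=b(w)+O(K)$.

The largest non-null block has $\gg m$ units, and some block not parallel to it has at least $K$. Swapping these two, when they are adjacent, changes the area by $\gg Km$. Reversing the order of the blocks negates the area. So some order gives $A(\gamma(w'))\gg Km$. On the other hand, $A(\gamma(w))=O(K_1m)$. By \eqref{eq:height}, $w'$ is higher than $w$ for large $K$, and the reverse order gives a lower word.
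\end{proof}

\begin{lemma}[No gaps]\label{lem:gaps}
There is a $K$ with the following property. If a fiber $p$ has a highest word and a lowest word of the form $w(x)$ that are both $K$-fat, then $E(p)$ is a progression with difference $D$.
\end{lemma}

\begin{proof}
We join the two words by a chain of pattern words in $p$. Let $x,x'$ be their multiplicities. In each word, move the units to the front one at a time, sorting them by type. Join the two sorted words using \eqref{eq:decomp}. First perform half of the copies of each exchange, rounded down, and then the rest. Finally use the bounded pair and replace the skeleton. Every word in the chain has at most two blocks of each type, and its multiplicity is at least $x/2$ or at least $x'/2-O(1)$. So it has two non-parallel blocks of size $\gg K$.

Let $w_1,w_2$ be consecutive in the chain and put $m=m(w_1)$. Their heights differ by $O(m)$. The largest non-null block of $w_1$, of type $c$ say, has $\gg m$ units. Some block not parallel to $c$ has $\gg K$ units. At one end of the second block, $\eta_c$ therefore differs by $\gg K$ from its value at the first block. The same holds in $w_2$, with the same sign, because block sizes and these differences change by $O(1)$.

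By Lemma~\ref{lem:chip}, $E(p)$ contains progressions with difference $D$ and length $\gg Km$ that start at $z(w_1)$ and at $z(w_2)$ and run in the same direction. For large $K$, one of them covers the interval between these two heights.
\end{proof}

\section{Highest words and convex polygons}\label{sec:highest}

We select two words in each fiber $p$.
\begin{itemize}
\item $w_p$ is a highest word of the form $w(x)$. Within its pattern, we take $x$ lexicographically largest among the highest words of $p$.
\item $w_p^+$ is highest among the positive pattern words of $p$. We take it in a pattern whose blocks are all at slots with $\rho=1$, and in which blocks with the same direction are consecutive.
\end{itemize}

Fix a pattern and put $\vc=D\bar c$ for each loop $c$. For $y\in\R_{\ge0}^\Loops$, let $\gamma_y$ be the path from the origin with edges $y_c\vc$, in the order of the pattern, and let $\vv(y)$ be its endpoint. The height $z(w(x))$ is a polynomial of degree at most two in $x$, with quadratic part $A(\gamma_x)$.

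Let $\Omega(y)$ be the convex polygon, possibly degenerate, whose edges are the $y_c\vc$ and $-\vv(y)$. Define
$$M(P(y))=\max\{|\Omega(y')| : y'\in\R_{\ge0}^\Loops,\ P(y')=P(y)\}.$$
This function does not depend on the pattern.

For a linear set $X=x_0+\sum\N y_i$ of multiplicities, put $\Cone X=\sum\R_{\ge0}y_i$. A loop is \emph{active} if its multiplicity is unbounded on $X$.

\begin{definition}
The set $X$ is \emph{flat} if its active loops are pairwise parallel. It is \emph{convex} if for every $y\in\Cone X$ we have $A(\gamma_y)=M(P(y))$, and $\vq\wedge\vv(y)\ge0$ for all points $\vq$ of $\gamma_y$.
\end{definition}

\begin{proposition}[Form of highest words]\label{prop:cover}
There are finitely many flat sets and convex sets, in various patterns, such that:
\begin{itemize}
\item[(a)] every $w_p^+$ lies in one of them;
\item[(b)] if $d\le1$, every $w_p$ lies in one of them;
\item[(c)] for any $d$, $w_p$ lies in one of them for all but $O(n^{d+1/2})$ fibers of length $n$.
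\end{itemize}
\end{proposition}

\begin{proof}
Call $x$ \emph{stable} if the height of $w(x)$ cannot be raised by one exchange that inserts its units at ends of blocks. The gain from such an exchange is an affine function of $x$, so stability is a Presburger condition. All selected words are stable. By (P1) it is enough to treat the selected words in one linear set $X=x_0+\sum\N y_i$ of stable multiplicities, and we may assume that $\vv(X)$ lies in a closed quadrant of $\M$.

We use induction on the number of periods. We may therefore discard any part of $X$ on which the coefficient of some period is bounded. Assume $X$ is not flat. Implied constants may now depend on $X$.

\smallskip
\emph{First-order conditions.} Let $y$ be in the relative interior of $\Cone X$, and let $\Omega$ be the convex hull of $\gamma_y$. It has nonempty interior. Put
$$\sigma(c)=\max_{\vq\in\Omega}\vq\wedge\vc\ \ge 0,$$
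and let $\vq_c$ be the point where the edge of type $c$ begins.

An exchange that deletes only active types is available far out in $X$. So the linear part of its gain is nonpositive on $\Cone X$. By \eqref{eq:insert}, this linear part is the sum of $\vq\wedge\vc$ over the inserted units, minus the same sum over the deleted units. Here $\vq$ is the vertex of $\gamma_y$ where the change is made. The exchange $(e_c,e_c)$ shows that $\vq_c\wedge\vc=\sigma(c)$ for active $c$. Exchanges generate the real cone of relations, so we also get
\begin{equation}\label{eq:first}
\sum_cx'_c\sigma(c)\le\sum_cx_c\sigma(c)
\end{equation}
whenever $x,x'\in\R_{\ge0}^\Loops$, $P(x)=P(x')$ and $x$ is supported on active loops. Note that $\sum y_c\sigma(c)=2A(\gamma_y)$.

The equality $\vq_c\wedge\vc=\sigma(c)$ says that $\gamma_y$ runs counterclockwise along $\partial\Omega$. Let $\vr_1,\vr_2,\dots$ be its successive directions, which do not depend on $y$. There are three possibilities: no direction recurs; only $\vr_1$ recurs, as the last direction; or both $\vr_1$ and $\vr_2$ recur. In the second, $\vv(y)=\nu(y)\vr_1$ for a linear form $\nu$. Since a quadrant contains no line, either $\nu\le0$ on $\Cone X$ or $\nu>0$ on its relative interior.

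\smallskip
\emph{Case 1: no direction recurs, or only $\vr_1$ recurs and $\nu\le0$.} Then $\gamma_y$ goes round at most once. Together with its chord it bounds $\Omega$, so $\Omega=\Omega(y)$, $A(\gamma_y)=|\Omega|$ and $\min_{\vq\in\Omega}\vq\wedge\vv(y)=0$. If $P(y')=P(y)$, then \eqref{eq:minkowski} and \eqref{eq:first} give
$$2\sqrt{|\Omega|\,|\Omega(y')|}\le\sum y'_c\sigma(c)\le\sum y_c\sigma(c)=2|\Omega|.$$
Thus $A(\gamma_y)=M(P(y))$. For $y$ on the boundary of the cone, add $\varepsilon\sum y_i$ to both $y$ and $y'$ and let $\varepsilon\to0$. Hence $X$ is convex.

Only this case occurs in the patterns chosen for the words $w_p^+$, which proves (a). From now on we consider the words $w_p$.

\smallskip
\emph{Case 2: $\vr_1$ and $\vr_2$ both recur.} There are active blocks $c_1,c_2,c_3,c_4$, in this order, with directions $\vr_1,\vr_2,\vr_1,\vr_2$. Move $k$ units of $c_3$ back to the block $c_1$, and $k$ units of $c_4$ back to the block $c_2$. Each move is along one side of $\Omega$, so on its own it would gain $k$ times a quantity that is constant on $X$. Together they gain $k^2\,\vc_3\wedge\vc_4+O(k)$, which is positive for a fixed large $k$. A highest word therefore has $x_{c_3}<k$ or $x_{c_4}<k$, and induction applies.

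\smallskip
\emph{Case 3: only $\vr_1$ recurs, and $\nu>0$.} Choose coordinates on $\M$ with $\vr_1=(1,0)$ and the standard area form. The path starts on the bottom side of $\Omega$, goes round once, and overshoots by $\nu$. Let $\mu$ be the vertical width of $\Omega$, which is linear in $y$, and let $\Delta$ be its diameter.

Cut $\gamma_y$ at a top vertex $\vq$ and swap the two parts. This adds $\vv(y)\wedge\vq=\nu\mu$ to the area. Reorder the non-null blocks of $w(x_0+y)$ in the same way and apply \eqref{eq:height}. We find that a highest word satisfies
\begin{equation}\label{eq:overlap}
\nu(y)\,\mu(y)=O(\Delta+1).
\end{equation}

Suppose first that $d\le1$. Take active loops $c$ and $c'$ from the first and last stretches in direction $\vr_1$. Write $P(c)$ for $P(e_c)$. If $P(c)$ and $P(c')$ are proportional, we can trade units between these two blocks without leaving the fiber. The height is affine along this trade, since the loops are parallel. By the choice of $w_p$, one of $x_c,x_{c'}$ is then bounded, and induction applies.

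If they are not proportional, we claim that $\Delta=O(\mu)$. This is clear if no active loop has direction $-\vr_1$, because the edges off the bottom side then have total length $O(\mu)$. So let $e$ be an active loop with direction $-\vr_1$. Applying \eqref{eq:first} in both directions, we find a linear functional $\lambda$ with $\lambda(P(f))=\sigma(f)$ for all active $f$. We have $\sigma(c)=\sigma(c')=0$, while $\sigma(e)$ is a positive constant times $\mu$. So $P(c),P(c'),P(e)$ are independent. They lie in the space $W$ of pairs $(v,n)$ with shadow on $\R\vr_1$. As $\dim W=d+2\le3$, they span $W$, and $\lambda$ has norm $O(\mu)$ on $W$.

Now take active loops $f,f'$ pointing up and down. Choose constants $\alpha,\alpha'>0$ such that the shadows of $\alpha P(f)$ and $\alpha'P(f')$ have vertical components $1$ and $-1$. Their sum lies in $W$, so $\alpha\sigma(f)+\alpha'\sigma(f')=O(\mu)$. But this quantity is the horizontal width of $\Omega$, up to $O(\mu)$. The claim follows. By \eqref{eq:overlap}, one of $\nu(y),\mu(y)$ is bounded at a highest word. Both are positive on some period, so induction applies. This proves (b).

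Finally, let $d$ be arbitrary. We bound the number of fibers of length $n$ with $w_p\in X$. Give $V\otimes\R$ the norm whose unit ball is the convex hull of the $\pi c/|c|$. Write $P(y)=(v,n')$ and $s=n'-\|v\|\ge0$. For any loop $c$, we can write $P(y)=P(y')$ with $y'\ge0$ and $y'_c,y'_{c^{-1}}\gg s$. Choose $c$ with $\sigma(c)+\sigma(c^{-1})\gg\Delta$. Then \eqref{eq:first} gives $s\Delta\ll A(\gamma_y)=|\Omega|\ll\mu\Delta$, so $s=O(\mu)$.

By \eqref{eq:overlap}, either $\nu$ or $s$ is $O(\sqrt n)$. The position of the fiber is a lattice point of size $O(n)$. It is boundedly close to the subspace of dimension $d+1$ where the shadow lies on $\R\vr_1$. Either its shadow is $O(\sqrt n)$, or its norm is $n+O(\sqrt n)$. There are $O(n^{d+1/2})$ such points, and each carries boundedly many fibers. This proves (c).
\end{proof}

\section{The growth series}\label{sec:series}

Replacing $(z,\wedge)$ by $(-z,-\wedge)$ gives a version of Proposition~\ref{prop:cover} for lowest words. Choose $K_1$ at least as large as the constant of Lemma~\ref{lem:gaps}, and so large that no word in a flat set of either version is $K_1$-fat. Take $K_2$ from Lemma~\ref{lem:fat}, and call the $K_2$-fat fibers simply \emph{fat}.

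In a fat fiber $p$, neither $w_p$ nor $w_p^+$ is in a flat set, and $E(p)$ has no gaps. Let $t(p)=\max E(p)$. Let $t^*(p)$ be the greatest height of a word of $p$ that lies in one of the convex sets. Moving the units of $w_p$ to the front, in order, changes its height by $O(n)$. Hence
\begin{equation}\label{eq:tstar}
t(p)-O(n)\le z(w_p^+)\le t^*(p)\le t(p).
\end{equation}

\begin{lemma}[Linear comparison]\label{lem:compare}
The sum of $t^*(p)$ over the fat fibers of length $n$ is a rational sequence.
\end{lemma}

\begin{proof}
Let $X,X'$ be convex sets. The pairs in $X\times X'$ that give words in the same fiber form a Presburger set. Consider one of its linear pieces. A vector $(y,y')$ in the cone of that piece has $y\in\Cone X$, $y'\in\Cone X'$ and $P(y)=P(y')$. The difference of the two heights thus has quadratic part $M(P(y))-M(P(y'))=0$, and is affine on the piece.

So the relation ``in the same fiber and at least as high'' is Presburger on the union of the convex sets. Breaking ties lexicographically, we obtain a Presburger set that contains exactly one word of height $t^*(p)$ from each fat fiber. Apply (P2) to the height polynomials.
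\end{proof}

Let $\Exc^+(n)$ be the sum of $(t(p)-t^*(p))/D$ over the fat fibers of length $n$. Let $\Exc^-(n)$ be its counterpart for lowest words.

\begin{proposition}\label{prop:series}
The sequence $\beta_S-\Exc^+-\Exc^-$ is rational, and $0\le\Exc^\pm(n)=O(n^{d+3/2})$. If $\rho$ is trivial or $d\le1$, then $\Exc^\pm=0$.
\end{proposition}

\begin{proof}
A fat fiber has $|E(p)|=1+(\max E(p)-\min E(p))/D$, and the fat fibers are indexed by a Presburger set. The first claim follows from Lemmas~\ref{lem:thin} and~\ref{lem:compare}. The bound follows from \eqref{eq:tstar} and Proposition~\ref{prop:cover}(c). If $\rho$ is trivial, every pattern word is positive, so $t(p)=z(w_p^+)=t^*(p)$. If $d\le1$, use Proposition~\ref{prop:cover}(b).
\end{proof}

This proves pan-rationality in cases (2) and (3) of Theorem~\ref{thm:main}. We turn to the converse.

\section{Isolating a family of words}\label{sec:isolation}

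Let $G$ be virtually nilpotent and not virtually abelian. Take $\zeta\ne1$ in the last nontrivial term of the lower central series of $N$. It has finitely many conjugates in $G$. They are all central in $N$ and have position $0$. By residual finiteness, we may replace $N$ by a smaller normal subgroup of finite index that contains none of $\zeta,\zeta^2,\dots,\zeta^{28}$. We keep the same map $\pi$.

Fix a nonzero $\phi\in V^*$, and put
$$\Phi=\{\pm\phi\rho(g):g\in G\},\qquad \|g\|=\max_{\psi\in\Phi}\psi(\pi g).$$
Then $\|g^{-1}\|=\|g\|$. Since $\pi(N)$ is a lattice in $V$, every $g$ is a product of two elements of norm at most $\|g\|/2+O(1)$.

Fix also a set of \emph{states}. It is either $\{1\}$, or $\{1,f\}$ where $f\in G$ satisfies $\phi\rho(f)\ne\pm\phi$. In the second case we move the origin so that $\phi(\pi f)=0$.

\begin{definition}
A \emph{diagram} is a finite directed graph on the states, with edges labeled by elements of $N$, together with numbers $L,\delta>0$. Each label $g$ must be \emph{long}, meaning $\phi(\pi g)=L$, or \emph{short}, meaning $\phi(\pi g)=L-\delta$. The diagram has \emph{margin} $\Lambda$ if $\psi(\pi g)\le L-\Lambda$ for all labels $g$ and all $\psi\in\Phi\setminus\{\phi\}$.

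Let $\Count_k(n)$ be the number of triples $(q,g,q')$ such that $g$ is the product of the labels along a path from $q$ to $q'$ with $n$ edges, exactly $k$ of them short.
\end{definition}

\begin{lemma}[Isolation]\label{lem:isolation}
There is a constant $C$, independent of the diagram, with the following property. If $G$ is pan-rational, $1\le k\le4$, and the diagram has margin $\Lambda\ge2k\delta+C$, then $\Count_k$ is rational.
\end{lemma}

\begin{proof}
Constants implied by $O(1)$ are independent of the diagram. Put
$$J=\{0,1,\dots,k+3\},\qquad J'=\{0,1,k+2,k+3\}.$$
For $i\ge1$, the $i$-fold sumset $iJ'$ is the union of the integer intervals $[l(k+2),\,l(k+2)+i]$ with $0\le l\le i$. So $iJ\setminus iJ'$ has $i(k+1-i)$ elements if $i\le k$, and is empty otherwise.

\smallskip
\emph{The letters.} An edge from $q$ to $q'$ with label $g$ gives the letter $q^{-1}gq'$ if it is long. It gives the letters $q^{-1}g\zeta^jq'$, $j\in J$, if it is short. Let $T$ be the set of these letters, and define $T'\subset T$ using $J'$ instead of $J$. Such a letter $s$ has
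$$\pi s=\rho(q)^{-1}(\pi g+\pi q'-\pi q).$$
The functional $\phi\rho(q)$ takes the value $L$ or $L-\delta$ on $\pi s$. We say that it is the one \emph{preferred} by $s$. All other members of $\Phi$ take values at most $L-\Lambda+O(1)$. Similarly, $s^{-1}$ prefers $-\phi\rho(q')$. The functionals $\pm\phi\rho(q)$, as $q$ ranges over the states, are distinct.

Call a word in $T^{\pm1}$ \emph{straight} if it or its inverse follows a path in the diagram. For a two-letter word $ss'$ we have $\psi(\pi(ss'))=\psi(\pi s)+\psi\rho(s)(\pi s')$. Both terms can use the preferred functional only if $ss'$ is straight. Otherwise $\|ss'\|\le2L-\Lambda+O(1)$, and $ss'$ is a product of two elements of norm at most $L-\Lambda/2+O(1)$. Also $L\ge\Lambda/2$, as we see by taking $\psi=-\phi$.

So for large $C$ there is a finite symmetric generating set $R_0\ni1$ of $G$ with two properties. Its elements have norm less than $L-k\delta$, and $R_0R_0$ contains the value of every two-letter word in $T^{\pm1}$ that is not straight. Let $\Xi$ be the product of the sets $\{\xi^j:|j|\le k+3\}$ over all conjugates $\xi$ of $\zeta$. Put
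$$R=R_0\Xi,\qquad S=T^{\pm1}\cup R,\qquad S'=T'^{\pm1}\cup R.$$
These sets are symmetric, and the elements of $R$ still have norm less than $L-k\delta$.

\smallskip
\emph{The difference of the balls.} Suppose that a word of length $n$ in $S$ contains a letter of $R$. A factor $\zeta^j$ in another letter can be moved next to that letter, where it becomes $\xi^{\pm j}$ for some conjugate $\xi$. Since
$$J+[-k-3,k+3]=J'+[-k-3,k+3],$$
we can replace $j$ by an element of $J'$ and absorb the difference in $\Xi$. Doing this letter by letter shows that the value lies in $S'^n$. The same holds for a word that is not straight, since it can be rewritten with a letter of $R$.

So every element of $S^n\setminus S'^n$, or its inverse, is the value $x=q^{-1}g\zeta^jq'$ of a path. If this path has $i$ short edges, then $j\in iJ\setminus iJ'$, and in particular $1\le i\le k$.

Conversely, let $x$ be such a value and put $\psi=\phi\rho(q)$. Then $\psi(\pi x)=nL-i\delta$. Let $s_1\cdots s_n$ be any spelling of $x$ in $S$. The number $\psi(\pi x)$ is the sum of the terms $\psi\rho(s_1\cdots s_{l-1})(\pi s_l)$, and each term is at most $L$. So each is at least $L-k\delta$. It follows that each $s_l$ lies in $T^{\pm1}$ and meets its preferred functional. By induction on $l$, the spelling follows a path from $q$, and this path has exactly $i$ short edges. The value $\rho(x)$ determines its final state. The choice of $N$ then determines $g$ and $j$, because $0\le j\le k(k+3)\le28$.

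Hence $x\notin S'^n$, the element $x$ determines $(i,q,g,q',j)$, and $x$ is not the inverse of another such value. We conclude that
$$\beta_S(n)-\beta_{S'}(n)=2\sum_{i=1}^k i(k+1-i)\,\Count_i(n).$$
The lemma follows by induction on $k$.
\end{proof}

\section{Irrational counts}\label{sec:irrational}

In the first two subsections we fix a $\rho(G)$-invariant rational inner product on $V$ and take $\phi=\langle\pi x,\cdot\,\rangle$ for some $x\in N$ with $\pi x\ne0$. By Cauchy--Schwarz, $\psi(\pi x)<\phi(\pi x)$ for all other $\psi\in\Phi$. So labels with positions $M\pi x+O(1)$ give a margin $\gg M$. With $\delta$ fixed, Lemma~\ref{lem:isolation} applies once $M$ is large.

\subsection{Class at least three}

\begin{proposition}[Binary quadratic forms]\label{prop:class3}
If $\g$ has class at least three, then $G$ is not pan-rational.
\end{proposition}

\begin{proof}
In characteristic zero, a Lie algebra with $\ad_X^2=0$ for all $X$ has class at most two. So there is a deepest term $\g_r$ of the lower central series on which some $\ad_X^2$ is nonzero. Choose $X$ and $Y\in\g_r$ with $[X,[X,Y]]\ne0$. This is a Zariski open condition on $X$, so we may assume $X\notin[\g,\g]$.

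Every $\ad_Z^2$ kills $[X,Y]\in\g_{r+1}$. By polarization, $\ad_X\ad_Y+\ad_Y\ad_X$ kills it too. So does $\ad_X\ad_Y-\ad_Y\ad_X=\ad_{[X,Y]}$. Hence $X$ and $Y$ generate a subalgebra of class exactly three.

Scale $X$ so that $x=\exp X\in N$. Subtract a multiple of $X$ from $Y$ and scale it, so that $y=\exp Y\in N$ and $\phi(\pi y)<0$. Use one state, the long label $a=x^M$, and the short label $ya$. A path with short edges at times $0\le t_1<\dots<t_k<n$ has value $\prod_i(a^{t_i}ya^{-t_i})\cdot a^n$. Put $W=[MX,Y]$, $Z_1=[MX,W]\ne0$ and $Z_2=[Y,W]$. The logarithm of the product over $i$ is
$$kY+\Big(\sum t_i\Big)W+\frac12\Big(\sum t_i^2\Big)Z_1+\frac12\sum_{i<j}(t_j-t_i)\,Z_2 ,$$
and $W$ is not in the span of $Z_1$ and $Z_2$.

Take $k=3$ if $Z_2\in\Q Z_1$, and $k=4$ otherwise. In both cases the value records exactly $k-2$ independent linear forms in $(t_i)$, and one polynomial with quadratic part $\sum t_i^2$. Fix the values of the linear forms and complete the square. The remaining datum is then $F(\xi)$, where $F$ is a fixed positive definite integral binary form. The point $\xi\in\Z^2$ has size $O(n)$ and determines $(t_i)$.

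The integers represented by $F$ have density zero \cite{bernays}, and each integer of size $O(n^2)$ has $O(n^\varepsilon)$ representations. Hence $\Count_k(n)=o(n^k)$ and $\Count_k(n)\gg n^{k-\varepsilon}$. This is (I2).
\end{proof}

\subsection{Class two, with a non-scalar action}

\begin{proposition}[The multiplication table]\label{prop:table}
If $\g$ has class two and $\rho(G)\not\subseteq\{\pm1\}$, then $G$ is not pan-rational.
\end{proposition}

\begin{proof}
Take $f$ with $\rho(f)\ne\pm1$. Choose $x\in N$ that is not central in $N$ and has $\rho(f)\pi x\ne\pm\pi x$; this only requires avoiding three proper subspaces of $V$. Then $\phi\rho(f)\ne\pm\phi$. Choose $y\in N$ with $[x,y]\ne1$ and $\phi(\pi y)=0$.

Use the states $1$ and $f$. There is a long edge $a=x^M$ from $1$ to itself, and a long edge $b=x^My$ from $f$ to itself. There is a short edge $u=x^{M-1}$ in each direction between the states. A path from $1$ with three short edges has value $a^iub^jua^kub^l$ in the Heisenberg group $\langle x,y\rangle$. Given $n$, this value determines, and is determined by, the numbers $j+l$ and $j(Mk+2M-2)$. Paths from $f$ give the same count. Thus
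$$\Count_3(n)=2\sum_{r+s=n-3}\#\{\,j(Mk+2M-2): 0\le j\le r,\ 0\le k\le s\,\}.$$
This is $o(n^3)$ by \cite{erdos}, and it is $\gg n^{3-\varepsilon}$ by the divisor bound. Again (I2) holds.
\end{proof}

\subsection{Class two, with a scalar action}

\begin{proposition}[Logarithmic volumes]\label{prop:logs}
If $\g$ has class two, $\rho(G)\subseteq\{\pm1\}$, and $\g$ is not of the form $\h\oplus\Q^d$, then $G$ is not pan-rational.
\end{proposition}

\begin{proof}
We first find elements of $\g$, independent in $V$, that generate one of three subalgebras:
\begin{itemize}
\item[(A)] the five-dimensional Heisenberg algebra;
\item[(B)] the free algebra of class two on three generators;
\item[(C)] $\langle X,Y_1,Y_2\rangle$, where $[Y_1,Y_2]=0$ and the $[X,Y_i]$ are independent.
\end{itemize}
If $\dim[\g,\g]=1$, the bracket has rank at least four and we get (A). Otherwise take independent brackets $[X,Y]$ and $[X',Y']$. Some three elements have brackets spanning at least a plane. Indeed, if no three of $X,Y,X',Y'$ do, then $X,Y$ commute with $X',Y'$, and the triple $X+X',Y,Y'$ works. Every bivector in dimension three is decomposable, so such a triple gives (B) or (C).

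In each case we use one state, and we may prescribe $\phi$ freely on the generators. We will give labels in the rational group of the subalgebra, with $L=1$, $\delta=1/10$ and $k\le2$. Multiplying the generators by a sufficiently divisible integer $M$ is an automorphism of the subalgebra. It moves the labels into $N$ without changing $\Count_k$. Since $\Phi=\{\pm\phi\}$, the margin becomes $19M/10$, and Lemma~\ref{lem:isolation} applies for large $M$. It remains to verify (I1). Below, $B$ is a large constant.

\smallskip
\emph{Case (A).} All symplectic forms on $\Q^4$ are equivalent. So we can take generators with
$$[X_1,X_2]=[X_2,X_3]=[X_3,X_4]=2Z,\quad [X_4,X_1]=Z,\quad [X_1,X_3]=[X_2,X_4]=0.$$
Put $\phi(X_i)=1$. The long labels are $\exp(X_i+\frac j{20}Z)$ for $0\le j\le B$, the short label is $\exp(\frac9{10}X_1)$, and $k=1$.

Fix the number $x_i$ of labels of each kind. The $Z$-coordinates lie in $\frac1{20}\Z$. Adjacent transpositions change them by $O(1)$, so the choices of $j$ fill all gaps. To maximize the $Z$-coordinate we may keep equal letters together. Any order of the four kinds reverses some edge of the cycle $1\to2\to3\to4\to1$, and for each edge there is an order that reverses it alone. So the $Z$-coordinates fill an interval of length $\sum w_i-2\min w_i+O(n)$, where
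$$(w_1,w_2,w_3,w_4)=(2x_1x_2,\ 2x_2x_3,\ 2x_3x_4,\ x_4x_1).$$
Substitute $\alpha=x_1/(x_1+x_3)$ and $\beta=x_2/(x_2+x_4)$. We get $\Count_1(n)\sim(r+r'I)n^5$ with $r,r'\in\Q$ and $r'\ne0$, where
$$I=\int_0^1\!\!\int_0^1\min\{\beta F,(1-\beta)F'\}\,d\beta\,d\alpha=\int_0^1\frac{FF'}{2(F+F')}\,d\alpha,$$
$F=2\min(\alpha,1-\alpha)$ and $F'=\min(\alpha,2-2\alpha)$. The last integrand is linear on $[0,\frac12]$ and on $[\frac23,1]$. In between it equals $\alpha+1-\frac2{2-\alpha}$. Hence $I\in\Q-2\log\frac98$, which is irrational.

\smallskip
\emph{Case (B).} Call the generators $X,Y,U$, with $\phi$ equal to $1,1,\frac9{10}$ on them. Put $Z=[X,Y]$. The long labels are $\exp(X+jZ)$ and $\exp(Y+jZ)$ for $0\le j\le B$, the short label is $\exp U$, and $k=2$.

A word gives a monotone lattice path from $(0,0)$ to $(x,y)$ with two marked points $(i_1,j_1)\le(i_2,j_2)$. Its value records $x$, $y$, $i_1+i_2$, $j_1+j_2$ and a $Z$-coordinate. The last is $I-xy/2$ plus the sum of the parameters $j$, where $I$ counts the pairs with $X$ before $Y$. For given marks, $I$ takes all integer values between its extremes, and its minimum is $i_1(j_2-j_1)+i_2(y-j_2)$. Moving the marks by one step changes this by $O(n)$, so the choices of $j$ again fill all gaps.

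Write $i_{1,2}=x(\alpha\mp\xi)$ and $y-j_{1,2}=y(\beta\pm\theta)$. Here $\alpha,\beta\in[0,1]$ are recorded by the value, while
$$0\le\xi\le\hat\alpha=\min(\alpha,1-\alpha),\qquad 0\le\theta\le\hat\beta=\min(\beta,1-\beta).$$
The minimum above is $xy(\alpha\beta+\alpha\theta+\beta\xi-3\xi\theta)$. This is affine in each of $\xi$ and $\theta$, so it is smallest at a corner. The least value of $I$ is therefore $xy\,m(\alpha,\beta)+O(n)$, where
$$m(\alpha,\beta)=\alpha\beta-\big(3\hat\alpha\hat\beta-\alpha\hat\beta-\beta\hat\alpha\big)_+ .$$
Exchanging $X$ and $Y$ gives the greatest value. Summing, we find $\Count_2(n)\sim\frac2{15}\big(1-2\iint m\big)n^5$.

For $\alpha\le\frac12$ the positive part is $\alpha(2\hat\beta-\beta)_+$, which has a rational integral. The same holds for $\beta\le\frac12$. On the remaining square, put $s=1-\alpha$ and $t=1-\beta$. There the positive part contributes
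$$\int_0^{1/2}\!\!\int_0^{1/2}(5st-s-t)_+\,dt\,ds=\int_{1/3}^{1/2}\frac{(3s-1)^2}{8(5s-1)}\,ds\ \in\ \Q+\tfrac1{250}\log\tfrac94 .$$

\smallskip
\emph{Case (C).} Identify the abelian ideal spanned by the $Y_i$ and the $[X,Y_i]$ with $\Q^2\times\Q^2$. Then $\exp(tX)$ acts on it by $(y,z)\mapsto(y,z+ty)$. Put $\phi(X)=1$ and $\phi(Y_i)=0$, and let
$$u_1=(1,0),\quad u_2=(0,1),\quad u_3=(1,1),\quad u_4=(1,-1).$$
The long labels are $\exp(y,z)\exp X$, where $y$ is the sum of a subset of the $u_j$, and $z\in\frac1{10}\Z^2$ has $|z|\le B$. The short label is $\exp(\frac9{10}X)$, and $k=1$.

The value of a word is determined by a point of $\Z^2\times\frac1{10}\Z^2$. Divide the two components by $n$ and by $n^2$. The rescaled point lies within $O(1/n)$ of the convex body
$$\mathcal Z=\Big\{\sum_j\int_0^1\epsilon_j(t)\,(u_j,tu_j)\,dt\ :\ 0\le\epsilon_j\le1\Big\}.$$

Conversely, suppose a lattice point rescales into a fixed compact subset of the interior of $\mathcal Z$, and $n$ is large. After subtracting $(4,4,0,0)$, it is a combination of the vectors $(u_j,iu_j)$, $8\le i\le n-2$, with coefficients in $[0,1]$. We may assume that at most four coefficients are fractional. Round these down and put the short label last. The first eight labels can supply any $y$ in $\{0,\dots,8\}^2$, which corrects the first component. The choices of $z$ correct the error of $O(n)$ in the second. Hence $\Count_1(n)\sim100\operatorname{vol}(\mathcal Z)\,n^6$.

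The volume formula for zonotopes gives, in the limit,
$$\operatorname{vol}\mathcal Z=\frac1{4!}\sum_{j_1,\dots,j_4}\int_{[0,1]^4}\big|\det(u_{j_l},t_lu_{j_l})_{l=1}^4\big|\,dt .$$
If an index is repeated, say $j_1=j_2$, the determinant is a constant times $(t_1-t_2)(t_3-t_4)$, and the integral is rational. The other terms all equal the integral of
$$\big|(t_3-t_1)(t_4-t_2)+(t_3-t_2)(t_4-t_1)\big| .$$
The two products have the same sign unless the pairs $\{t_1,t_2\}$ and $\{t_3,t_4\}$ interlace. The eight interlacing orders are equivalent by symmetry. For $t_1<t_3<t_2<t_4$, put $\ell=t_4-t_1$, $t_3-t_1=\ell\alpha$ and $t_4-t_2=\ell\beta$. The integrand becomes $\ell^2|1-\alpha-\beta-\alpha\beta|$ on the triangle $\alpha+\beta\le1$. So, modulo $\Q$, the volume is a nonzero rational multiple of
$$\iint(1-\alpha-\beta-\alpha\beta)_+=\int_0^1\frac{(1-\alpha)^2}{2(1+\alpha)}\,d\alpha=2\log2-\tfrac54 .\qedhere$$
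\end{proof}

\section{Overlapping paths}\label{sec:overlap}

One family of groups remains. Here we show that the error term in Proposition~\ref{prop:series} can really occur.

\begin{proposition}\label{prop:overlap}
If $\g=\h\oplus\Q^d$ with $d\ge2$, and $\rho(G)=\{\pm1\}$, then $G$ is not pan-rational.
\end{proposition}

\begin{proof}
We find a generating set with $\Exc^+(n)\gg n^{d+1}\log n$. By Proposition~\ref{prop:series}, the sequence $\Exc^++\Exc^-$ then satisfies (I2), so $\beta_S$ is not rational.

\smallskip
\emph{The generators.} Take $\tau\in G$ with $\rho(\tau)=-1$, and move the origin so that $\pi\tau=0$. Use coordinates $(a,b;r)$ on $V$, where $(a,b)$ is the shadow, with the standard area form, and $r\in\Q^d$. Let $\phi=r_1+\dots+r_d$. Fix a generating set $R$. After dilating the coordinates, we may assume that $N$ contains the elements listed next, and that $|b|$ and $|\phi|$ are at most $1/10$ on $\pi(R)$. (Heights need no longer be integers, which does not matter.) Let
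\begin{gather*}
\pi s_0=(-1,0;e_1),\qquad\pi s_1=(1,0;e_1),\qquad\pi s_2=(1,0;e_2),\\
\pi s_i=(0,0;e_i)\quad(3\le i\le d),\qquad\pi u=(0,1;0).
\end{gather*}
Give $s_1$ height $1$, give $s_2$ height $-1$, and give the others height $0$. Let $S$ consist of $R$, the $s_i$, the elements $u$, $u\tau$, $u^{-1}\tau$, and their inverses.

A letter $s$ at a slot $q$ makes the \emph{step} $\rho(q)\pi s$. A step is \emph{forward} if it is $\pi s_i$, and \emph{backward} if it is $-\pi s_i$. It is \emph{vertical} if it is $\pm\pi u$, and \emph{small} if it comes from $R$. The letter of an $s_1$-step has height $1$ when $\rho(q)=1$ and height $-1$ otherwise. For an $s_2$-step it is the other way round.

\smallskip
\emph{The fibers.} Consider the words
$$w^*=s_1^{m_1}\,u^k\,s_0^{m_0}\,u^{1-k}(u^{-1}\tau)\,s_2^{-m_2}\cdots s_d^{-m_d}$$
of length $n=\sum m_i+2k$. The shadow goes right, up, left, down and right again. It ends at $(\nu,0)$, where $\nu=m_1+m_2-m_0$, and $z(w^*)=km_0+m_1+m_2+O(1)$. For a small constant $\varepsilon$ and a large constant $K$, we require
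$$m_i\ge\frac n{10d},\qquad K\le k\le n^{1/3},\qquad K\le\nu\le\frac{\varepsilon n}k .$$
There are $\gg n^{d-1}\sum_kn/k\gg n^d\log n$ such words. They lie in distinct fat fibers $p$. It suffices to show that $t^*(p)<z(w^*)-\varepsilon n$ for each of them.

\smallskip
\emph{Nearly highest words.} Let $w\in p$ have $z(w)\ge z(w^*)-\varepsilon n$. Suppose it has $n_b$ backward, $n_v$ vertical and $n_s$ small steps. Since $\phi(\pi w)=n-2k$, we have
$$2n_b+n_v+\tfrac9{10}n_s\le2k .$$
The vectors $\pi s_i$ are independent, so $w$ has $m_i+O(k)$ forward steps of each kind. Let $b_{\min}$ and $b_{\max}$ be the extreme levels of its path, and put $\mu=b_{\max}-b_{\min}$. The path ends at level $0$, so
$$2\mu\le n_v+\tfrac1{10}n_s\le2k-2n_b-\tfrac45n_s .$$
Let $n_w$ count the $s_1$-steps and $s_2$-steps whose letter has height $-1$. Computing the area as $-\int b\,da$ gives
\begin{multline*}
z(w^*)-z(w)=(k-\mu)m_0+\sum_{s_0\text{-steps}}(b_{\max}-b)\\
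+\sum_{s_1\text{- and }s_2\text{-steps}}(b-b_{\min})+2n_w+O(k^2+k\nu).
\end{multline*}
The first four terms on the right are nonnegative, so each is $O(\varepsilon n)$. For small $\varepsilon$, the first of them forces $n_b=n_s=0$. Then the levels are integers, $\mu=k$ and $n_v=2k$. Apart from $O(\varepsilon n)$ steps, the $s_0$-steps are at the top level, the $s_1$-steps are at the bottom level with $\rho=1$, and the $s_2$-steps are at the bottom level with $\rho=-1$.

The sign $\rho$ changes only at vertical steps, so the path visits the bottom level twice. It has only $2\mu$ vertical steps. It must therefore start at the bottom, rise monotonically to the top, and descend monotonically to the bottom. The first visit to the bottom has $\rho=1$, so the second has $\rho=-1$. Thus the path reaches the top with $a\ge m_1-O(\varepsilon n)>0$, and leaves it with $a\le-m_2+O(\varepsilon n)<0$. It passes through $(0,k)$.

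Suppose $w=w(x_0+y)$ lies in one of the convex sets. Its path is then boundedly close to $\gamma_y$. So $\gamma_y$ contains a point $\vq=(0,k)+O(1)$, and $\vv(y)=(\nu,0)+O(1)$. This gives
$$\vq\wedge\vv(y)=-k\nu+O(k+\nu)<0$$
when $K$ is large, contrary to the definition of a convex set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The groups in (1) are pan-rational by \cite{benson83}, and those in (2) and (3) by Proposition~\ref{prop:series}. Conversely, let $G$ be pan-rational and not virtually abelian. Then $\g$ has class two by Proposition~\ref{prop:class3}, and $\rho(G)\subseteq\{\pm1\}$ by Proposition~\ref{prop:table}. Proposition~\ref{prop:logs} gives $\g\cong\h\oplus\Q^d$. If $\rho$ is nontrivial, then $d\le1$ by Proposition~\ref{prop:overlap}.
\end{proof}

\section{Applications, remarks, and questions}

\subsection{Examples}

A free nilpotent group is pan-rational only if it is abelian or equal to $H$. This rules out a possibility raised in \cite{ds}.

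The Bishop--Elder group $H\rtimes C_2$ is not pan-rational, although it contains $H$ with index two. The group $H\times D_\infty$ is not pan-rational, although both factors are. If $C_2$ acts on $H\times\Z^d$ by inverting each standard generator, then $(H\times\Z^d)\rtimes C_2$ is pan-rational exactly when $d\le1$.

\subsection{Transcendence}

By the P\'olya--Carlson theorem \cite{carlson}, a power series with integer coefficients that converges in the unit disc is either rational or has the unit circle as a natural boundary. So every group of polynomial growth not listed in Theorem~\ref{thm:main} has a growth series that is transcendental, and in fact not D-finite.

\subsection{Open questions}

Lemma~\ref{lem:isolation} produces a short list of generating sets, at least one of which has irrational growth. It does not say which one, and it gives no information about standard generators.

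\begin{question}
Which free nilpotent groups have rational growth in their standard generators?
\end{question}

A second question from \cite{ds} is also not settled here.

\begin{question}
Does every finitely generated nilpotent group have rational growth for at least one generating set?
\end{question}

\end{document}
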